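\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}[1]{\mathbb{CP}^{#1}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Sp}{\mathrm{Sp}}


\begin{document}
\title[Symplectomorphisms of projective hypersurfaces]{On the realization of diffeomorphisms of projective hypersurfaces by symplectomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth projective hypersurface of complex dimension at least three and of large degree. We prove that a diffeomorphism of $X$ is isotopic to a symplectomorphism if and only if it preserves the class of the symplectic form and the homotopy class of the almost complex structure. For threefolds we show that degree $5$, or any degree $\ge 8$, is enough, and that every orientation-preserving diffeomorphism is then isotopic to a product of Dehn twists in Lagrangian spheres. It follows that every embedded three-sphere in the quintic with primitive homology class is isotopic to a Lagrangian one. The main geometric ingredient is that every Weinstein domain with suitable tangent bundle embeds symplectically in hypersurfaces of large degree.
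\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Homological Mirror Symmetry context}

Sheridan's immersed Lagrangian sphere in the pair of pants \cite{Sh11} lifts to a collection of embedded spheres in each Fermat hypersurface. These were used to compute the Fukaya categories of Calabi--Yau and Fano hypersurfaces \cite{Sh15,Sh16}; see \cite{Ue} for hypersurfaces of general type. A central motivation for such computations is to understand the Lagrangian spheres and symplectomorphisms of a projective variety, and to decide whether they all come from algebraic geometry \cite{Do00,Sm}. Sheridan and Smith \cite{SS} used mirror symmetry in this way for certain K3 surfaces, and Greer \cite{Gr} found rigid Calabi--Yau threefolds containing Lagrangian spheres which are not vanishing cycles. See \cite{KSW} for further results and questions.

The Fukaya category can distinguish symplectomorphisms, but it does not construct them. The basic existence question is which diffeomorphisms are isotopic to symplectomorphisms. For hypersurfaces in $\CP{4}$, Kreck and Su computed the smooth mapping class group \cite{KS}, and Hain showed that the monodromy subgroup has infinite index in it \cite{Ha}. Randal-Williams determined this subgroup, and asked whether symplectomorphisms realize anything more \cite[\S 1]{RW}. We answer the existence question in all dimensions $\ge3$, for large degree.

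\subsection{Hypersurfaces of large degree}

Let $X\subset\CP{n+1}$ be a smooth hypersurface of degree $d$, with the Fubini--Study form $\omega$ and complex structure $J$. A symplectomorphism preserves $[\omega]$ and the homotopy class of $J$. Our main result is that there is no further obstruction.

\begin{thm}\label{thm:main}
For every $n\ge3$ there is a $d_0(n)$ with the following property. If $d\ge d_0(n)$, then a diffeomorphism $\phi$ of $X$ is isotopic to a symplectomorphism if and only if $\phi^*[\omega]=[\omega]$ and $\phi^*J$ is homotopic to $J$ through almost complex structures.
\end{thm}

\subsection{Threefolds}

When $n=3$ the two conditions hold for every orientation-preserving diffeomorphism. Here we can be explicit about the degree, and obtain an analogue of the Dehn--Lickorish theorem which covers the quintic.

\begin{thm}\label{thm:three}
Let $X\subset\CP{4}$ be a smooth hypersurface of degree $d=5$ or $d\ge8$. Every orientation-preserving diffeomorphism of $X$ is isotopic to a product of Dehn twists in Lagrangian spheres and their inverses.
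\end{thm}

In these degrees, all four questions in \cite[\S1]{RW} therefore have negative answers.

\begin{rmk}
The bound $d_0(n)$ is not effective. We leave open the case $n=2$, and the threefolds of degrees $3,4,6,7$. We prove nothing about smoothly trivial symplectomorphisms.
\end{rmk}

\subsection{Motivation: plane curves}

When $n=1$, Moser's theorem makes every orientation-preserving diffeomorphism isotopic to a symplectomorphism. The monodromy group is smaller, because it preserves a $(d-3)$-spin structure, and a vanishing cycle has winding number zero with respect to that structure \cite{Sa}. The other mapping classes are obtained by twisting in curves of non-zero winding number.

In higher dimensions the spin structure becomes a twisted stable framing of $TX$. Two new difficulties appear. First, Lagrangian spheres of non-zero winding number have to be constructed. Second, the mapping torus of a diffeomorphism preserving the framing has a twisted framed bordism class, which vanishes for products of twists in vanishing cycles. To realize every bordism class we use the monodromies of contact open books.

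\subsection{Outline of the paper}

In Section \ref{sec:fram} we introduce the framing and compute how Dehn twists change it. The framing, and the idea of studying its stabilizer through the theorems of Galatius and Randal-Williams, come from \cite{RW}.

In Section \ref{sec:emb} we embed Weinstein domains in hypersurfaces of large degree. The closest result we know is Gayet's, that every closed real hypersurface of $\R^{n+1}$ is diffeomorphic to a Lagrangian in all hypersurfaces of large degree \cite{Ga}. Donaldson's technique was combined with H\"ormander's estimate on Stein domains in \cite{GP}.

In Section \ref{sec:stab} we show that the stabilizer of the framing consists of symplectic classes, and prove Theorem \ref{thm:main}.

In Section \ref{sec:three} we prove Theorem \ref{thm:three}, using Lagrangian $SU(2)$-orbits modelled on Chiang's \cite{Ch,EL}. Section \ref{sec:app} contains applications.

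\section{Framings of hypersurfaces}\label{sec:fram}

The aim of this section is to reduce our theorems to statements about diffeomorphisms which preserve a framing. Throughout, $n\ge3$ and $d\ge5$.

\subsection{Topology and monodromy}

Let $\xi=\mathcal{O}(1)$, let $x=c_1(\xi)=[\omega]$, and let $H=H_n(X;\Z)$. By the Lefschetz theorem, $X$ is simply connected with torsion-free homology, and $x:X\to\CP{\infty}$ is $n$-connected. The Hurewicz theorem gives $\pi_n(X)\cong H_{n+1}(\CP{n+1},X)$. For $n$ even this is the primitive sublattice of $H$. For $n$ odd it is an extension of $H$ by $\Z/d$.

We consider the subgroups
\[\cM\subset\cS\subset\cF\subset\Mod:=\pi_0\mathrm{Diff}^+(X).\]
Here $\cM$ is the monodromy group of the family of all smooth hypersurfaces of degree $d$, $\cS$ consists of the classes of symplectomorphisms, and $\cF$ consists of the classes satisfying the two conditions of Theorem \ref{thm:main}.

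Fix a vanishing cycle $V\subset X$. By Picard--Lefschetz theory, $\cM$ is generated by the $\cM$-conjugates of the Dehn twist $\tau_V$, and for $n$ odd the orbit of $[V]$ spans $H$. We use the following results of Beauville \cite{Be}, Ebeling \cite{Eb} and Janssen \cite{Ja}; see also \cite[\S2.2]{RW}.

\begin{thm}\label{thm:known}
\begin{enumerate}
\item Let $n$ be even. The image of $\cM$ has index at most $2$ in the group of isometries of $H$ fixing the dual of $x^{n/2}$. The orbit of $[V]$ consists of all $v\in\pi_n(X)$ with $v\cdot v=V\cdot V$ and $v\cdot\pi_n(X)=\Z$.
\item Let $n$ be odd. The image $\Gamma_0$ of $\cM$ in $\Sp(H)$ is the whole group if $d$ is even. If $d$ is odd, it is the stabilizer of a quadratic refinement $q:H/2\to\Z/2$.
\item Let $n$ be odd, let $\Lambda$ be the Milnor lattice of $z_1^d+\dots+z_{n+1}^d$, and let $q_\Lambda$ be the quadratic refinement equal to $1$ on vanishing cycles. The vanishing cycles form a single monodromy orbit, consisting of all $v$ with $q_\Lambda(v)=1$ and $v\cdot\Lambda=\Z$.
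\end{enumerate}
\end{thm}

\subsection{The framing}

\begin{defn}
A {\bf $d$-framing} of a complex vector bundle $E$ of rank $n$ is a line bundle $\zeta$ together with a stable isomorphism
\[E\oplus\zeta^{d}\oplus\C\cong\zeta^{\oplus(n+2)},\]
where $\zeta^d$ is the tensor power. Equivalently, it is a lift of the stable class of $E$ along the map $\CP{\infty}\to BU$ classifying $\eta_d:=\xi^{\oplus(n+2)}-\xi^d-\C$.
\end{defn}

The Euler and normal sequences give $TX$ a $d$-framing $\ell$, with $\zeta=\xi$. The same holds for any symplectic submanifold of $\CP{n+1}$ cut out transversally by a smooth section of $\xi^d$, with the induced coorientation. This construction is continuous in families.

Let $\widetilde{\cF}$ be the group of isotopy classes of diffeomorphisms $\phi$ preserving $x$ and equipped with a homotopy from $\phi^*J$ to $J$. It surjects onto $\cF$, and symplectomorphisms have canonical lifts to it. As $H^1(X)=0$, the isomorphism $\phi^*\xi\cong\xi$ is unique up to homotopy. So $\widetilde{\cF}$ acts by affine maps on the set of homotopy classes of $d$-framings with line bundle $\xi$, which is a torsor under $K^{-1}(X)$. This group vanishes for $n$ even. For $n$ odd,
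\[K^{-1}(X)\cong\mathrm{Hom}(H,\pi_n(U))\cong H,\]
using $\pi_n(U)\cong\Z$ and the intersection form. We write $\phi^*\ell=\ell+c(\phi)$.

\begin{defn}
Let $\cK\subset\cF$ be the image of the stabilizer of $\ell$ in $\widetilde{\cF}$.
\end{defn}

Since $\ell$ is defined on the universal family, $\cM\subset\cK$.

For $n$ odd, $\ell$ determines a quadratic refinement $\mu:\pi_n(X)\to\Z/2$ of the intersection form. It counts the double points of an immersion $S^n\times D^n\to X$ compatible with the framing; see \cite[Chapter 5]{Wa70} and \cite[\S3.4]{RW}. The group $\cK$ preserves $\mu$.

\begin{lem}\label{lem:orbit}
For $n$ odd, the image of $\cK$ in $\Sp(H)$ is $\Gamma_0$. For every $n$ and every $\phi\in\cK$, there is a $\psi\in\cM$ with $\phi_*[V]=\psi_*[V]$ in $\pi_n(X)$.
\end{lem}

\begin{proof}
If $n$ and $d$ are odd, then $\mu$ vanishes on $\Z/d$ and descends to $H/2$. Distinct quadratic refinements have distinct stabilizers, so $\mu=q$. This proves the first claim.

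For $n$ even, the second claim follows from Theorem \ref{thm:known}(1). For $n$ odd, take $X$ to be Fermat and $V$ in its affine part, which is the Milnor fibre in Theorem \ref{thm:known}(3). Its monodromy is realized by loops of smooth projective hypersurfaces. The map $\Lambda\to\pi_n(X)$ is surjective: by the Gysin sequence its cokernel embeds in $H_{n-1}(\CP{n},X\cap\CP{n})=0$.

The pullback of $\mu$ to $\Lambda$ is invariant under Picard--Lefschetz transvections, so it equals $q_\Lambda$. Thus any lift $v$ of $\phi_*[V]$ has $q_\Lambda(v)=1$ and $v\cdot\Lambda=\Z$, and lies in the orbit of $[V]$.
\end{proof}

\subsection{Winding numbers and Dehn twists}

In this subsection $n$ is odd. Let $L=S^n/G\subset X$ be a Lagrangian spherical space form. The model Dehn twist on $T^*S^n$ is $O(n+1)$-equivariant, so it descends to a symplectomorphism $\tau_L$ supported near $L$ (see \cite{MW}). It acts on $H$ by $T_L^{\pm|G|}$, where $T_L(a)=a+(a\cdot L)[L]$.

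On $S^n$ the bundle $\xi$ is trivial, so $\ell$ stably trivializes $TS^n\otimes\C$. Another stable trivialization $\ell_0$ comes from $S^n\subset\R^{n+1}$.

\begin{defn}
The {\bf winding number} $k(L)\in\pi_n(U)=\Z$ is the difference between $\ell$ and $\ell_0$. We only need it up to sign.
\end{defn}

\begin{lem}\label{lem:twist}
We have $c(\tau_L)=\pm k(L)[L]$.
\end{lem}

\begin{proof}
The pullback of $\xi$ to $D^*S^n$ is trivial, with $G$ acting by a character. So $\tau=\tau_L$ lifts to $\xi$, and $\tau^*\ell=g\cdot\ell$ for a stable gauge transformation $g$ which is the identity away from $L$. It follows that $c(\tau)=\pm\kappa[L]$, where $\kappa\in\pi_n(U)$ is the class of $g$ on a cotangent disc $D$.

We compute $\kappa$ in the cover $D^*S^n$. Write $\ell=h\cdot\ell_0$ and $\tau^*\ell_0=g_0\cdot\ell_0$, so that $g=(h\circ\tau)g_0h^{-1}$. Since $h|_D$ is nullhomotopic,
\[\kappa=[g_0|_D]+[(h\circ\tau)h^{-1}|_D].\]
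The second term is the class of $h$ on the sphere $\tau(D)\cup-D$. That sphere is homotopic to the zero section up to orientation, so the term is $\pm k(L)$.

For the first term, take a reflection in $O(n+1)$ fixing the centre of $D$. It commutes with $\tau$, changes $\ell_0$ by a constant matrix, and reverses the orientation of $D$. Hence $[g_0|_D]=-[g_0|_D]$, and the term is zero.
\end{proof}

\begin{prop}\label{prop:move}
Suppose either that $n$ is even, or that $n$ is odd and $X$ contains Lagrangian spherical space forms $L_i$ with primitive classes in $H$ and $\gcd_i k(L_i)=1$. Then $\cF=\cS\cdot\cK$.
\end{prop}

\begin{proof}
For $n$ even, $\cK=\cF$. Let $n$ be odd, and let $\hat S\subset\hat F$ be the groups of affine maps of the torsor of framings induced by symplectomorphisms and by $\widetilde{\cF}$. We must show that $\hat S$ and $\hat F$ have the same orbit through $\ell$. By Lemma \ref{lem:orbit}, the stabilizer of $\ell$ in either group is $\Gamma_0$.

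Let $N\subset H$ be the group of translations in $\hat S$. It is $\Gamma_0$-invariant. The $\Gamma_0$-orbit of a primitive vector $a$ spans $H$: its span contains $(a\cdot v)v$, and hence $(a\cdot v)H$, for every vanishing class $v$, and the integers $a\cdot v$ generate $\Z$.

The linear part of $\tau_{L_i}^2$ is the identity modulo $2$, so it lies in $\Gamma_0$. Lemma \ref{lem:twist} then gives $2k(L_i)[L_i]\in N$ for all $i$, and therefore $2H\subset N$.

Choose $L=L_i$ with $k(L)$ odd. If the linear part of $\tau_L$ lies in $\Gamma_0$, then $k(L)H\subset N$. So $N=H$, and $\hat S$ is transitive.

Otherwise $d$ is odd, and modulo $2$ the linear part is a transvection in a non-zero vector with $q=0$. By Witt's theorem, its $\Gamma_0$-conjugates give all such transvections, while those with $q=1$ come from $\Gamma_0$. Transvections generate $\Sp(H/2)$, and $\Gamma_0$ contains the level $2$ subgroup, so $\hat S$ surjects onto $\Sp(H)$. The translation subgroup of $\hat F$ is thus $\Sp(H)$-invariant and contains $2H$, so it is $2H$ or $H$. If it were $H$, the stabilizer of $\ell$ in $\hat F$ would be $\Sp(H)\neq\Gamma_0$. Hence it is $2H$, and $\hat F=\hat S$.
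\end{proof}

\section{Weinstein domains in hypersurfaces}\label{sec:emb}

The aim of this section is to prove the following.

\begin{thm}\label{thm:emb}
Let $W$ be a Weinstein domain of dimension $2n$ with $H^1(W;\R)=0$. Suppose $TW$ has an $r$-framing whose line bundle $\zeta$ satisfies $\zeta^m\cong\C$; it is then also a $d$-framing for every $d\equiv r\pmod m$. For all sufficiently large such $d$, there is an embedding $W\to X$ which is symplectic up to a positive constant factor, and which pulls $\ell$ back to the given framing up to homotopy.
\end{thm}

\begin{proof}
{\bf Step 1: a neighbourhood of $W$ in projective space.}
After a Weinstein homotopy, which does not change the completion, $W$ is a Stein domain with plurisubharmonic function $\rho_W$ \cite[Theorem 1.1 and Corollary 11.21]{CE}. Using the Liouville flow, it suffices to embed some sublevel set containing all the critical points.

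Give $\zeta$ its flat unitary structure. Let $E$ be the total space of $\zeta^r$, with tautological section $w$ and plurisubharmonic function $\rho=\rho_W+|w|^2$. Write $E_c=\{\rho\le c\}$. Fix levels $c_0<\dots<c_4$ lying above the critical values of $\rho_W$ and below its boundary value.

The domain $W$ has an $n$-dimensional spine. So $\zeta$ is classified by a map $f:W\to\CP{n+1}$, and the framing comes from an isomorphism $TW\oplus\zeta^r\cong f^*T\CP{n+1}$. By the Smale--Hirsch theorem, the resulting monomorphism is homotopic to the differential of an immersion. Generically this immersion is injective near the spine, so we may take it to be an embedding. Since $\zeta$ is torsion, $f^*[\omega]=0$.

Gromov's $h$-principle for isosymplectic embeddings of open manifolds in codimension two \cite[12.1.1]{EM} now gives a symplectic embedding of the interior of $W$ with the same formal data. It extends to a neighbourhood of the zero section of $E$. The Liouville flow of $E$ shrinks $E_{c_4}$ into this neighbourhood, preserving the zero section. So, after multiplying $\rho$ and the $c_i$ by a small constant, we may assume that
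\[E_{c_4}\subset\CP{n+1},\qquad\omega|_{E_{c_4}}=\tfrac{i}{\pi}\partial\bar\partial\rho.\]

{\bf Step 2: two sections.}
Choose an $\omega$-compatible almost complex structure $J'$ on $\CP{n+1}$ extending the complex structure of $E_{c_4}$. Over $E_{c_4}$, the prequantum bundle $\xi$ is the tensor product of a flat unitary bundle with the trivial holomorphic bundle in which $|1|=e^{-\rho}$. The flat factor is $\zeta$, because $H^1(W;\R)=0$. Since $\zeta^d=\zeta^r$, the section $w$ defines a holomorphic section $\sigma_d$ of $\xi^d$ over $E_{c_4}$, with
\[|\sigma_d|=|w|\,e^{-d\rho}.\]

Donaldson \cite{Do96} constructs uniformly bounded, asymptotically $J'$-holomorphic sections $s_d$ of $\xi^d$ which are uniformly transverse to zero. We may assume that $s_d$ is holomorphic on $E_{c_3}$, for the following reason.

The section $s_d$ is a linear combination, with bounded coefficients, of $O(d^{n+1})$ Gaussian peak sections cut off at radius $d^{-1/3}$. Where $J'$ is integrable we build these from local holomorphic frames. Their failure to be holomorphic then comes only from the cut-off, where they have size $O(e^{-Cd^{1/3}})$ for some $C>0$. So $\bar\partial s_d=O(d^{-\infty})$, with all derivatives, on a Stein sublevel set slightly larger than $E_{c_3}$. H\"ormander's $L^2$ estimate with weight $e^{-2d\rho}$, followed by interior elliptic estimates, gives a solution of $\bar\partial u=\bar\partial s_d$ which is $O(d^{-\infty})$ with derivatives near $E_{c_3}$. Subtracting a cut-off of $u$ from $s_d$ preserves all of Donaldson's estimates.

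By Auroux's uniqueness theorem \cite[Theorem 2]{Au}, for large $d$ the zero set of $s_d$ is independent of all choices, including $J'$, up to isotopy through symplectic submanifolds cut out transversally by sections of $\xi^d$. For the standard complex structure the sections can be chosen holomorphic \cite{Do96}. Hence $s_d^{-1}(0)$ is isotopic in this sense to $X$.

{\bf Step 3: a pencil.}
Let $\chi$ be a cut-off function equal to $1$ on $E_{c_3}$ and supported in the interior of $E_{c_4}$. Consider
\[s_{d,t}=s_d+t\chi\sigma_d,\qquad t\in\C,\quad|t|<e^{dc_1}.\]
On the complement of the interior of $E_{c_2}$, the perturbation is exponentially small in $C^1$. So there, for large $d$, the zero set is transversally cut out and symplectic for every $t$.

On $E_{c_3}$ the section $s_{d,t}$ is holomorphic. The pairs $(t,p)$ for which $p$ is a singular zero of $s_{d,t}$ form an analytic set, which is proper over the $t$-disc. Its image is an analytic subset of the disc not containing $0$, and so is discrete. Choose a path avoiding it, from $0$ to some $t_1$ with $|t_1|\ge\frac12e^{dc_1}$. Along this path the zero sets are smooth and symplectic. By Moser's theorem, $Z=s_{d,t_1}^{-1}(0)$ is symplectomorphic to $X$, compatibly with the framings.

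On $E_{c_0}$, the equation of $Z$ has the form $w+h=0$, where $h$ is a holomorphic section of $\zeta^r$ with $|h|=O(e^{-d(c_1-c_0)})$. So $Z$ contains a graph which is $C^\infty$-close to the zero section, over a slightly smaller sublevel set of $\rho_W$. Moser's theorem, after shrinking once more, gives a symplectic embedding of a sublevel set containing all critical points. It is $C^1$-close to the embedding of Step 1, so it induces the given framing.
\end{proof}

\begin{cor}\label{cor:move}
For every $n\ge3$ and all large $d$, we have $\cF=\cS\cdot\cK$.
\end{cor}

\begin{proof}
By Proposition \ref{prop:move} we may assume $n$ is odd. Let $W$ be the plumbing of two copies of $D^*S^n$ at one point, with $\zeta$ trivial. The stable trivializations of $TW$ form a torsor under $\pi_n(U)^2$, so we can choose one for which the first sphere has winding number $1$. Embed $W$ in $X$. The first sphere meets the second once, so its class is primitive, and Proposition \ref{prop:move} applies.
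\end{proof}

\section{The stabilizer of the framing}\label{sec:stab}

The aim of this section is to show that $\cK\subset\cS$ for large $d$. We first prove that $[\cK,\cK]\subset\cM$, and then realize the abelianization of $\cK$ by symplectomorphisms.

\subsection{The monodromy group is normal}

A {\bf framed sphere} is an orientation-preserving smooth embedding $e:D^*S^n\to X$. It has a Dehn twist $\tau_e\in\Mod$, and $e^*\ell$ is a stable real framing of $D^*S^n$.

\begin{lem}\label{lem:homotopic}
If two framed spheres $e_0,e_1$ have homotopic cores and $e_0^*\ell\simeq e_1^*\ell$, then $\tau_{e_1}=\tau_{e_0}^{\pm1}$.
\end{lem}

\begin{proof}
Let $\Sigma_i=e_i(S^n)\times\{\frac12\}\subset X\times[0,1]$, with the normal framing $T^*S^n\oplus\R\cong\R^{n+1}$. This is the attaching sphere of the handle of a Lefschetz fibration. Surgery on it therefore yields a copy of $X\times[0,1]$, in which the two ends are identified by the Dehn twist. If $\Sigma_0$ and $\Sigma_1$ are isotopic as spheres with normal framings, then $\tau_{e_0}$ and $\tau_{e_1}$ are pseudo-isotopic, and hence isotopic by Cerf's theorem \cite{Ce}.

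The manifold $X\times[0,1]$ is simply connected of dimension $2n+1$, so the underlying spheres are isotopic \cite{Hae}. The two normal framings then differ by some $\alpha\in\pi_n(SO(n+1))$. Comparing them with $\ell$ along the isotopy shows that $\alpha$ is stably trivial. Hence $\alpha=j\beta$ for some integer $j$, where $\beta$ is the clutching function of $TS^{n+1}$.

Suppose $n$ is odd. Push $\Sigma_i$ off itself along the first framing vector, and intersect $\Sigma_i$ with the vertical cylinder running from the push-off to $X\times\{1\}$. This intersection number is invariant under framed isotopy. It is computed inside $e_i(D^*S^n)\times[0,1]$, so it is the same for $i=0,1$. Changing the framing by $\alpha$ changes it by the Euler number $\pm2j$. So $j=0$.

Suppose $n$ is even, so that $2\beta=0$. Precomposing $e_1$ with multiplication by $-1$ on cotangent fibres inverts the Dehn twist. It changes the normal framing by $p\mapsto-r_p$, where $r_p$ is the reflection of $\R^{n+1}$ in $p^\perp$, and this map represents $\beta$. So we can arrange that $\alpha=0$, at the cost of inverting $\tau_{e_1}$.
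\end{proof}

\begin{lem}\label{lem:torelli}
The subgroup $\mathcal{T}\subset\Mod$ acting trivially on $H_*(X;\Z)$ is solvable.
\end{lem}

\begin{proof}
Its image in the group of homotopy self-equivalences is nilpotent \cite{DZ}. By Cerf's theorem, the kernel is a quotient of the smooth structure group of $X\times[0,1]$ relative to its boundary. The surgery exact sequence \cite[Chapter 10]{Wa70} exhibits that group as an extension of a subgroup of $[\Sigma X_+,G/O]$ by a quotient of $L_{2n+2}(\Z)$. Both are abelian.
\end{proof}

\begin{prop}\label{prop:normal}
The group $\cM$ is normal in $\cK$, and $\cK/\cM$ is solvable.
\end{prop}

\begin{proof}
Let $e$ be a Weinstein neighbourhood of $V$, and let $\phi\in\cK$. By Lemma \ref{lem:orbit}, there is a $\psi\in\cM$ such that $\phi\circ e$ and $\psi\circ e$ have homotopic cores. Both $\phi$ and $\psi$ preserve $\ell$, so Lemma \ref{lem:homotopic} gives
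\[\phi\tau_V\phi^{-1}=\psi\tau_V^{\pm1}\psi^{-1}\in\cM.\]
This proves normality. Elements of $\cK$ fix $x$, and so act trivially on $H_i(X)$ for $i\ne n$. By Theorem \ref{thm:known} and Lemma \ref{lem:orbit}, $\cM\cdot(\mathcal{T}\cap\cK)$ has index at most $2$ in $\cK$. Now apply Lemma \ref{lem:torelli}.
\end{proof}

\subsection{The abelianization}\label{subsec:ab}

Let $(\bar B,\eta)$ be one of the following spaces with a stable complex bundle of rank $n$:
\begin{itemize}
\item[(a)] $\bar B=\CP{\infty}$ and $\eta=\eta_d$;
\item[(b)] $n=3$, $\bar B=\CP{\infty}\times BSU$, and $\eta$ is the sum of $\eta_d$ and the universal bundle.
\end{itemize}
Let $B=\bar B\times_{BU}BU(n)$ be the homotopy pullback, and let $\theta:B\to BO(2n)$ be the resulting tangential structure. The framing $\ell$ gives a $\theta$-structure $X\to B$, which is $n$-connected.

Let $\Gamma^\theta$ be the fundamental group of the moduli space of $\theta$-manifolds, based at $X$. Its image in $\Mod$ is the stabilizer of the homotopy class of the $\theta$-structure. In case (a), this image is $\cK$.

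Let $\Omega(\bar B,\eta)$ be the bordism group of $(2n+1)$-manifolds whose stable tangent bundle is pulled back from $\eta$. It is $\pi_1$ of the Thom spectrum $\bar B^{-\eta}$. The mapping torus, with the bounding framing on the base circle, defines a homomorphism $b:\Gamma^\theta\to\Omega(\bar B,\eta)$.

\begin{prop}\label{prop:grw}
Suppose that $n=3$ or that $d$ is large. Then the commutator subgroup of $\Gamma^\theta$ is perfect. The kernel of $b$ is generated by this subgroup together with a lift of $\tau_V$.
\end{prop}

\begin{proof}
We use \cite[Corollary 1.8]{GRW2}. It concerns a simply connected $2n$-manifold, $2n\ge6$, with an $n$-connected $\theta$-structure of genus $g$. It says that the Pontryagin--Thom map, from its moduli space to a component of $\Omega^\infty MT\theta$, is an isomorphism on $H_i$ for $3i\le g-4$, with any local coefficients on the target.

Hyperbolic planes in the quadratic module $\pi_n(X)$ are realized, by the Whitney trick, by the disjoint copies of $(S^n\times S^n)\setminus D^{2n}$ which the genus counts \cite{GRW1}. There are at least $101$ such planes when $n=3$, and their number tends to infinity with $d$ in general. So the theorem applies with $i=1$. Constant coefficients give $H_1(\Gamma^\theta)=\pi_1(MT\theta)$. Coefficients in the group ring of $\pi_1(MT\theta)$ show that the commutator subgroup has trivial $H_1$.

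The fibre $U/U(n)$ of $B\to\bar B$ is $2n$-connected, with $\pi_{2n+1}=\Z$. By the Thom and Hurewicz theorems, $\pi_2(\bar B^{-\eta},MT\theta)\cong\Z$, detected by the relative Chern class $c_{n+1}$. So we have an exact sequence
\[\Z\to\pi_1(MT\theta)\to\Omega(\bar B,\eta).\]
Let $\pi:Z\to D^2$ be a family of hypersurfaces with one nodal fibre and smooth total space. The virtual bundle $TZ-\pi^*TD^2$ is $d$-framed, and over the boundary it reduces to the vertical tangent bundle. The relative $c_{n+1}$ counts zeros of $d\pi$, so it is $\pm1$. Hence the monodromy $\tau_V$ of this family generates the image of $\Z$.
\end{proof}

\begin{cor}\label{cor:comm}
Under the same assumption, $[\cK,\cK]\subset\cM$.
\end{cor}

\begin{proof}
The group $[\cK,\cK]$ is perfect, so it has trivial image in the solvable group $\cK/\cM$.
\end{proof}

\subsection{Open books}

We now work in case (a). Regard $B(\Z/j)$ as the circle bundle of $\xi^j$ over $\CP{\infty}$.

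\begin{lem}\label{lem:torsion}
There is an $m$, depending only on $n$, such that $\Omega(B(\Z/m),\eta_d)\to\Omega(\CP{\infty},\eta_d)$ is surjective for every $d$.
\end{lem}

\begin{proof}
Let $a>0$ annihilate the stable stems $\pi^s_1,\dots,\pi^s_{2n-1}$. For each $j$ there is an exact sequence
\[\Omega(B(\Z/j),\eta_d)\to\Omega(\CP{\infty},\eta_d)\xrightarrow{u_j}A_j:=\pi_1\bigl((\CP{\infty})^{\xi^j-\eta_d}\bigr).\]
The $a$-th power map $\xi^j\to\xi^{aj}$ induces $p:A_j\to A_{aj}$, with $p\circ u_j=u_{aj}$.

The Atiyah--Hirzebruch filtration of $A_j$ has $n$ steps, whose quotients are subquotients of $H_{2i}(\CP{\infty};\pi^s_{2n-1-2i})$ for $0\le i<n$. The power map has fibrewise degree $a$, so $p$ vanishes on the associated graded groups. Thus $u_{a^n}=p^n\circ u_1=0$, and we take $m=a^n$.
\end{proof}

\begin{prop}\label{prop:openbook}
For large $d$, every element of $\Omega(\CP{\infty},\eta_d)$ is $b(\gamma)$ for some $\gamma\in\Gamma^\theta$ whose image in $\Mod$ lies in $\cS$.
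\end{prop}

\begin{proof}
The group $\Omega(B(\Z/m),\eta_d)$ is finite, and depends only on the residue $r$ of $d$ modulo $m$. By Lemma \ref{lem:torsion}, it therefore suffices to fix one element $[Y]\in\Omega(B(\Z/m),\eta_r)$ and realize its image, up to sign, for all large $d\equiv r$. After surgery, $Y$ is connected with finite fundamental group.

The stable complex structure of $Y$ comes from an almost contact structure \cite[Lemma 2.17]{BCS}, and hence from a contact structure \cite{BEM}. By the Giroux--Mohsen theorem \cite{Gi,HH}, this is supported by an open book
\[Y=W_\psi\cup(\partial W\times D^2).\]
Here $W$ is a Weinstein domain, $\psi$ is a symplectomorphism equal to the identity near $\partial W$, and $W_\psi$ is its mapping torus.

The manifold $Y$ is obtained from $W\times[0,1]$ by attaching handles of index at least $n+1$, so $\pi_1(W)=\pi_1(Y)$ is finite. On $W_\psi$ the contact distribution is homotopic to the vertical tangent bundle, as a symplectic bundle. So $TW$ inherits an $r$-framing whose line bundle has order dividing $m$.

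For large $d\equiv r$, embed $W$ in $X$ by Theorem \ref{thm:emb}. Extend $\psi$ by the identity on $X^\circ=X\setminus\mathrm{int}\,W$, to get a symplectomorphism $\hat\psi$ of $X$. As in Eliashberg's capping construction \cite{El}, form
\[Z=(Y\times[0,1])\cup_{\partial W\times D^2\times\{1\}}(X^\circ\times D^2).\]
This is a cobordism from $Y$ to $W_\psi\cup(X^\circ\times S^1)$, which is the mapping torus of $\hat\psi$.

Near the binding, the almost complex structure of the symplectization of $Y$ is homotopic to the product of those on a collar of $\partial W$ and on $D^2$. So it glues to the product structure on $X^\circ\times D^2$. Along the mapping torus, $TZ$ is then the sum of the vertical tangent bundle and the pullback of $TD^2$.

Since $D^2$ is contractible, the framing of $Y$ over $\partial W\times D^2$ is determined up to homotopy by its restriction to $\partial W$. Theorem \ref{thm:emb} provides a homotopy from the framing of $Y$ to $\ell$ over $W$. We use its restriction to $\partial W$ to glue the framing of $Y$ to the pullback of $\ell$ on $X^\circ\times D^2$.

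Thus $Z$ is a $(\CP{\infty},\eta_d)$-bordism. It induces a $d$-framing of the vertical tangent bundle of the mapping torus, which is homotopic to $\ell$ on a fibre. This defines a lift $\gamma\in\Gamma^\theta$ of $\hat\psi$ with $b(\gamma)=\pm[Y]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $d$ be large, and let $\Gamma'\subset\Gamma^\theta$ be the preimage of $\cS$. It contains the commutator subgroup by Corollary \ref{cor:comm}, and it contains every lift of $\tau_V$. So it contains $\ker b$, by Proposition \ref{prop:grw}. By Proposition \ref{prop:openbook}, $b$ is surjective on $\Gamma'$. Hence $\Gamma'=\Gamma^\theta$, which means that $\cK\subset\cS$. Corollary \ref{cor:move} now gives $\cF=\cS$.
\end{proof}

\section{Threefolds}\label{sec:three}

The aim of this section is to prove Theorem \ref{thm:three}. We replace Corollary \ref{cor:move} by an explicit construction, and Proposition \ref{prop:openbook} by the vanishing of a bordism group.

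\subsection{Lagrangian orbits}

We regard $\C^5$ as a representation of $SL_2(\C)$ in two ways.

{\bf (A)} Let $\C^5=\mathrm{Sym}^3\C^2\oplus\C$, with $z$ the coordinate on the second summand. Let $D$ be the discriminant of a binary cubic, normalized by $D(u^3+v^3)=1$. Put $w_s=(u^3+v^3,s)$ and $Q=D$.

{\bf (B)} Let $\C^5$ be the space of pairs $(y,\varphi)$, with $y\in\C^2$ and $\varphi$ a quadratic form on $\C^2$. It has invariants $R=\varphi(y)$ of degree $3$ and $\Delta=\det\varphi$ of degree $2$. Put $w_s=((1,0),u^2+sv^2)$ and $Q=R$. Then $R(w_s)=1$ and $\Delta(w_s)=s$.

In both cases, the map
\[\Phi:SL_2(\C)\times\C\to\{Q\ne0\}\subset\CP{4},\qquad\Phi(g,s)=[gw_s]\]
is a finite covering. Its deck group is a subgroup of $SU(2)$, acting on $SL_2(\C)$ from the right and on $s$ by roots of unity. In case (A), this is because $SL_2(\C)$ is transitive on triples of distinct points of $\CP{1}$, with binary dihedral stabilizer. In case (B), $(g,s)\mapsto gw_s$ is an isomorphism onto $\{R=1\}\subset\C^5$, and rescaling by a cube root of unity $\lambda$ corresponds to $\mathrm{diag}(\lambda,\lambda^{-1})$.

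We choose an invariant polynomial $F$ of degree $d$, a simple zero $s_0$ of $F(w_s)$, and an open interval $I$, as follows.
\[
\begin{array}{c|c|c|c|c}
\text{case}&d&F&s_0&I\\\hline
\text{(A)}&d\ge5&z^{d-4}(D-z^4)&1&(0,1)\\
\text{(B)}&d=5&\Delta R&0&(0,\infty)\\
\text{(B)}&d=9&(R^2-8\Delta^3)R&1/2&(1/2,\infty)\\
\text{(B)}&d\ge8,\ d\ne9&(R^2-8\Delta^3)\Delta^iR^j&1/2&(0,1/2)
\end{array}
\]
In the last row, $2i+3j=d-6$ with $i\ge1$ and $j\ge0$.

The orbit $L=SU(2)\cdot[w_{s_0}]$ is a spherical space form in the smooth locus of $\{F=0\}$. It is Lagrangian provided that $\langle Aw_{s_0},w_{s_0}\rangle=0$ for all $A\in\mathfrak{sl}_2$, for the invariant Hermitian metric used to define $\omega$.

For the raising and lowering operators this always holds, because no two weights occurring in the same summand of $w_{s_0}$ differ by $2$. For the diagonal generator it holds in case (A), where the weights $\pm3$ occur with equal norms. In case (B) the condition reads
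\[|(1,0)|^2=2|u^2|^2(1-s_0^2),\]
and since $s_0<1$ we can achieve it by scaling the metric on the first summand.

Choose $F'$ so that $X_t=\{F+tF'=0\}$ is smooth for small $t>0$. Symplectic parallel transport near $L$ gives Lagrangians $L_t\subset X_t$. A linear change of coordinates and further parallel transport identify $X_t$ with $X$, compatibly with the framings.

\begin{lem}\label{lem:k}
We have $k(L_t)=\pm8$ in case (A), and $k(L_t)=\pm3$ in case (B).
\end{lem}

\begin{proof}
By continuity we may compute at $t=0$. Let $w=w_{s_0}$, choose $\nu\in\C^5$ with $dF_w(\nu)=1$, and let $A_1,A_2,A_3$ be a basis of $\mathfrak{su}_2$. Over $SU(2)$, trivialize the tautological line by $gw$. Then $\ell$ identifies the left-invariant framing, together with the normal and radial directions, with the frame
\[gA_1w,\quad gA_2w,\quad gA_3w,\quad g\nu,\quad gw\]
of $\C^5$. So $\ell$ differs from the left-invariant framing by the representation $SU(2)\to U(5)$.

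Likewise, $\ell_0$ differs from the left-invariant framing by left multiplication on $\mathbb{H}\otimes_\R\C=\C^2\oplus\C^2$. The class of $\mathrm{Sym}^j\C^2$ in $\pi_3(U)=\Z$ is its Dynkin index $\binom{j+2}{3}$. We obtain $10-2=8$ in case (A), and $1+4-2=3$ in case (B).
\end{proof}

\begin{lem}\label{lem:prim}
The class $[L_t]\in H_3(X_t;\Z)$ is primitive.
\end{lem}

\begin{proof}
Let $U_t=\CP{4}\setminus X_t$. For small $\delta>0$,
\[T=\Phi\bigl(SU(2)\times\{|s-s_0|=\delta\}\bigr)\]
is a tube around $L$ in $U_0$. For $t\ll\delta$, its class in $H_4(U_t)$ is, up to sign, the image of $[L_t]$ under the tube homomorphism $H_3(X_t)\to H_4(U_t)$. So it suffices to find a class in $H^4(U_t;\Z)$ taking the value $\pm1$ on $T$.

Let $P\subset SL_2(\C)$ be the set of positive definite Hermitian matrices, and let $C=\Phi(P\times I)$. By polar decomposition, $C$ is an embedded $4$-manifold which meets $T$ transversally in one point.

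We claim that $C$ is closed in $U_0$. A point of $\bar C\setminus C$ with $Q\ne0$ has $s$ at an endpoint of $I$, where $F$ vanishes. Now consider a limit point with $Q=0$. If $Q$ divides $F$, then $F=0$ there. Otherwise $I$ is bounded, and the relation $z^4=s^4D$ or $\Delta^3=s^3R^2$ again forces $F=0$. This proves the claim, so $C$ is dual to a class $\alpha\in H^4(U_0;\Z)$ with $\alpha(T)=\pm1$.

The function $-\log\|F+tF'\|$, with the pointwise Fubini--Study norm, is strictly plurisubharmonic and exhausting on $U_t$. For small $t$, it has a regular sublevel set $K$ with $T\subset K\subset U_0$. By Morse theory, $U_t$ is obtained from $K$ by attaching cells of dimension at most $4$. So $\alpha|_K$ extends over $U_t$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:three}}

\begin{lem}\label{lem:bord}
In case (b) of Section \ref{subsec:ab}, the map $\Gamma^\theta\to\Mod$ is surjective and $\Omega(\bar B,\eta)=0$. Moreover $\cF=\Mod$.
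\end{lem}

\begin{proof}
An orientation-preserving diffeomorphism fixes $x$, because $x^3>0$. It therefore fixes $c_1(X)$, which determines $J$ up to homotopy \cite{Wa66}; see also \cite[\S3.2]{RW}. So $\cF=\Mod$. The lift of $TX-\eta_d$ to $BSU$ is unique up to homotopy, since $H^1(X)=0$. This gives the surjectivity.

The bordism group is computed by an Atiyah--Hirzebruch spectral sequence with $E^2=H_*(\CP{\infty};\Omega^{SU}_*)$. The only non-zero odd coefficient group in degrees $\le7$ is $\Omega_1^{SU}=\Z/2$, and the square of its generator is non-zero. So the only term of total degree $7$ is $H_6(\CP{\infty};\Z/2)$.

The $d^2$ differentials into and out of this term are dual to the twisted Steenrod square $x^i\mapsto(i+d-5)x^{i+1}$, for $i=3$ and $i=2$ respectively. The first is non-zero when $d$ is odd, and the second when $d$ is even. In both cases the term does not survive.
\end{proof}

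\begin{proof}[Proof of Theorem \ref{thm:three}]
Since $\gcd(8,3)=1$, Lemmas \ref{lem:k}, \ref{lem:prim} and \ref{lem:bord} and Proposition \ref{prop:move} give $\Mod=\cS\cdot\cK$.

Let $\mathcal{N}$ be the normal closure of $\cM$ in $\Mod$. By Proposition \ref{prop:normal}, $\cK$ normalizes $\cM$. So $\mathcal{N}$ is generated by the groups $\sigma\cM\sigma^{-1}$ with $\sigma\in\cS$, and hence by Dehn twists in Lagrangian spheres. It remains to show that $\mathcal{N}=\Mod$.

By Wall's splitting theorem \cite{Wa66}, $\Mod$ surjects onto $\Sp(H)$. The conjugates of $T_V$ generate $\Sp(H)$, so $\Mod=\mathcal{N}\cdot\mathcal{T}$. Thus $\Mod/\mathcal{N}$ is solvable, by Lemma \ref{lem:torelli}. By Proposition \ref{prop:grw} and Lemma \ref{lem:bord}, the abelianization of $\Mod$ is generated by $\tau_V\in\mathcal{N}$. So $\Mod/\mathcal{N}$ is also perfect, and hence trivial.
\end{proof}

\section{Applications}\label{sec:app}

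\subsection{Symplectic forms and Lagrangian spheres}

Theorem \ref{thm:main} can be read as a uniqueness statement.

\begin{cor}
Let $n\ge3$ and $d\ge d_0(n)$, and let $\omega'$ be a symplectic form on $X$ which is diffeomorphic to $\omega$. Then $\omega'$ is isotopic to $\omega$ if and only if the two forms are cohomologous and homotopic through non-degenerate $2$-forms.
\end{cor}

\begin{proof}
Necessity is clear. For sufficiency, write $\omega'=\phi^*\omega$ and pull $\omega$ back along an isotopy from $\phi$ to a symplectomorphism.
\end{proof}

\begin{cor}\label{cor:spheres}
Let $X\subset\CP{4}$ have degree $5$ or at least $8$. Every smoothly embedded $3$-sphere in $X$ with primitive homology class is smoothly isotopic to a Lagrangian sphere. Every primitive class in $H_3(X;\Z)$ is represented by a Lagrangian sphere.
\end{cor}

\begin{proof}
Let $S$ be such a sphere. By the Hurewicz theorem and the Whitney trick, there is an embedded sphere meeting $S$ transversally once. Both have trivial normal bundle, so $X=X_S\#(S^3\times S^3)$, with $S$ corresponding to a factor. The same applies to $V$.

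The manifolds $X_S$ and $X_V$ have the same cohomology ring and characteristic classes, so there is an orientation-preserving diffeomorphism between them \cite{Wa66,Ju}. Hence some element of $\Mod$ carries $V$ to $S$. By Theorem \ref{thm:three}, it is isotopic to a symplectomorphism. The second claim follows because $\Sp(H)$ is transitive on primitive vectors.
\end{proof}

\subsection{The mirror quintic}

Let $X$ be the quintic, and let $X^\vee$ be the smooth mirror quintic over the Novikov field. The following statement, unlike the rest of the paper, is conditional. It uses Sheridan's equivalence $D^\pi\mathcal{F}uk(X)\simeq D^bCoh(X^\vee)$, which rests on the foundational assumptions about the Fukaya category stated in \cite{Sh15}.

\begin{cor}
Assume this equivalence. Then every primitive class in the numerical Grothendieck group $N(X^\vee)$, including the class of a point, is the class of a spherical object. Spherical twists act on $N(X^\vee)$ as the full group $\Sp_{204}(\Z)$.
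\end{cor}

\begin{proof}
Graded Lagrangian spheres are unobstructed and give spherical objects. Their Euler pairing is the intersection pairing, up to an overall sign. Choose $204$ spheres forming a basis of $H$. Their classes span a unimodular sublattice of $N(X^\vee)$, and the rank of $N(X^\vee)$ is at most $\dim H^{ev}(X^\vee)=204$.

So $N(X^\vee)\cong H$, and the class of any Lagrangian sphere corresponds to its homology class. Both claims now follow from Corollary \ref{cor:spheres}, since transvections in primitive vectors generate $\Sp(H)$.
\end{proof}

By Theorem \ref{thm:known}, the monodromy of the family of quintics realizes only the proper subgroup preserving $q$.

\end{document}
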